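# Low-degree indistinguishability plus noise fools symmetric and spectral tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** The low-degree conjecture predicts that a symmetric distribution which looks random to polynomials of logarithmic degree also looks random to efficient algorithms, once a little noise is added. We prove it in two Gaussian settings, against tests of unbounded complexity. For every constant noise rate:

- The conjecture holds for permutation-invariant distributions on $\mathbb R^n$. Degree $O(\log n)$ suffices, and this order is necessary. Hsieh, Kane, Kothari, Li, Mohanty, and Tiegel had handled tests built from symmetric polynomials of degree $O(\log n/\log\log n)$.
- A distribution on symmetric matrices that fools polynomials of degree $O(\log n)$ fools, after noise, every function of the eigenvalues. In particular, the conjecture holds for orthogonally invariant distributions.

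In both settings the likelihood ratio of a noisy invariant distribution is polynomially close in $L_1$ to its low-degree part. The proofs extend an argument of Derksen, Ivanov, Lee, and Viola on bounded uniformity plus noise.

## 1 Introduction

Let $V$ be a finite-dimensional Euclidean space, $\gamma$ its standard Gaussian measure, and $Z\sim\gamma$. Norms, variances, and unlabelled expectations of functions refer to $\gamma$. Let $P$ be a distribution on $V$ with finite moments up to order $k$.

**Definition 1.** The *degree-$k$ likelihood ratio* of $P$ is the polynomial $L$ of degree at most $k$ such that $\mathbb E[Lq]=\mathbb E[q(P)]$ for all polynomials $q$ of degree at most $k$. The *advantage* is $\mathrm{Adv}_k(P):=\|L-1\|_2$.

Advantage zero means that $P$ matches $k$ Gaussian moments, which is the analogue of $k$-wise uniformity. Bounds on the advantage are a standard form of evidence that a testing problem is hard; see [KWB19].

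**Definition 2.** For $\rho\in(0,1)$, let $N_\rho(x):=\rho x+\sqrt{1-\rho^2}\,Z$ and $T_\rho f(x):=\mathbb E[f(N_\rho(x))]$. We write $N_\rho(P)$ when $x$ is drawn from $P$, independently of $Z$.

Hopkins [Hop18] conjectured that if $P$ is sufficiently symmetric and has bounded advantage at degree $(\log n)^{1+\Omega(1)}$, then no polynomial-time test separates a noisy copy of $P$ from the null distribution with vanishing error. Holmgren and Wein [HW21] showed that symmetry is needed. They also showed that resampling coordinates is too weak a noise for real data, and proposed the noise in Definition 2. For graphs, the quasi-polynomial version of the conjecture is false [BHJK25].

**Vectors.** The basic case is a vector whose law is invariant under permutations of the coordinates. For bits, Derksen, Ivanov, Lee, and Viola [DILV24] proved that $2k$-wise uniformity plus noise fools symmetric tests with error $O((e\rho)^{k/2})$. Hsieh et al. [HKKLMT26] proved statistical indistinguishability for bits from a bound on the advantage. For Gaussian vectors, their result is the strongest we know of. It covers tests based on symmetric polynomials of degree $O(\log n/\log\log n)$.

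**Question 3.** Does the low-degree conjecture hold for permutation-invariant distributions on $\mathbb R^n$?

**Spectral tests.** A main reason to trust logarithmic degree is that traces of powers approximate the top eigenvalue. This reasoning is rigorous when the top eigenvalue separates the two distributions by a gap [KWB19], but it does not cover finer statistics of the spectrum.

All eigenvalue tests have been ruled out for particular spiked models [MRZ15]. For general Gaussian matrix problems, [HKKLMT26] rules out constant-size subgraph statistics. For a non-Gaussian null distribution, the top eigenvalue can succeed even though the advantage vanishes [BHJK25].

**Question 4.** Against a Gaussian matrix, does small advantage plus noise fool every function of the spectrum?

### 1.1 Our results

We answer both questions positively. We work in two settings, each with a symmetry group.

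- **Vectors:** $V=\mathbb R^n$, and the group permutes coordinates.
- **Matrices:** $V$ consists of the real symmetric $n\times n$ matrices, with $|X|^2=\frac n2\operatorname{tr}X^2$. Then $\gamma$ is the Gaussian orthogonal ensemble with limiting spectrum $[-2,2]$. The orthogonal group acts by conjugation, so the invariant functions are the functions of the eigenvalues.

Below, $c$ and $C$ are positive constants that may change between occurrences. They depend only on fixed parameters such as the noise rate. All tests and sets are measurable, and logarithms are natural.

**Theorem 5.** For every $\rho\in(0,1)$ there are $c,C$ such that the following holds in both settings. Let $k\ge C\log n$, and let $P$ have degree-$k$ likelihood ratio $L$ and advantage $A$. For every invariant $f\colon V\to[-1,1]$,
$$\big|\mathbb E[f(N_\rho(P))]-\mathbb E[L\cdot T_\rho f]\big|\le C(1+A)n^{-c}.$$
Consequently,
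$$\big|\mathbb E[f(N_\rho(P))]-\mathbb E[f]\big|\le \rho A\sqrt{\operatorname{Var}f}+C(1+A)n^{-c}.$$

The second inequality follows from the first by Cauchy–Schwarz, since $\operatorname{Var}T_\rho f\le\rho^2\operatorname{Var}f$. The theorem assumes no symmetry of $P$, and its matrix case answers Question 4. When $P$ is invariant, the restriction on the test disappears.

**Corollary 6.** If in addition $P$ is invariant, then the density of $N_\rho(P)$ with respect to $\gamma$ is within $C(1+A)n^{-c}$ of $T_\rho L$ in $L_1$. In particular:

1. If $A=o(1)$, then $N_\rho(P)$ is $o(1)$-close to $\gamma$ in total variation.
2. If $A=O(1)$, then every event of probability $o(1)$ under $\gamma$ has probability $o(1)$ under $N_\rho(P)$.

*Proof.* The density and $T_\rho L$ are both invariant, so we can apply Theorem 5 to the sign of their difference. Both items follow from $|\mathbb E[1_E\,T_\rho L]-\gamma(E)|\le A\sqrt{\gamma(E)}$. ∎

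Item 2 answers Question 3. The degree cannot be lowered for vectors, even if the moments match exactly.

**Claim 7.** For every $\rho\in(0,1)$ there is a permutation-invariant $P$ on $\mathbb R^n$ with $\mathrm{Adv}_k(P)=0$ for $k\le c\log n$, such that a polynomial-time test separates $N_\rho(P)$ from $\gamma$ with error $o(1)$.

Section 4.1 extends the vector result to every fixed finite alphabet. For matrices that are invariant only under permutations, we make no claim about tests that use eigenvectors.

### 1.2 Balanced inputs

Our starting point is the argument of [DILV24], which has three steps.

1. A few moments force the input to be nearly balanced.
2. At a balanced input, an AM–GM bound on Krawtchouk polynomials controls every Fourier level, including levels about which the moments say nothing.
3. Cauchy–Schwarz handles the unbalanced inputs.

For bits, balance concerns a single number, the sum of the coordinates. Here we need an infinite sequence of statistics. For vectors, let $h_j$ be the orthonormal Hermite polynomials and put
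$$s_j(x):=n^{-1/2}\sum_i h_j(x_i).$$
For matrices, let $C_j$ be the Chebyshev polynomial with $C_j(z+1/z)=z^j+z^{-j}$, and put
$$s_j(X):=\operatorname{tr}C_j(X)+n\cdot 1[j=2].$$

**Definition 8.** A point $x\in V$ is *$(b,\sigma)$-balanced* if $|s_j(x)|\le b\,e^{\sigma j}$ for all $j\ge1$.

Theorem 5 rests on two lemmas, each valid in both settings. Here and in all proofs, $n$ is sufficiently large. For bounded $n$, Theorem 5 holds by increasing $C$.

**Lemma 9.** For all $r,\sigma,\varepsilon\in(0,1)$ there are $c,C$ such that the following holds. If $k\ge C\log n$ and $A=\mathrm{Adv}_k(P)$, then $N_r(P)$ is $(\sqrt{\varepsilon\log n},\sigma)$-balanced except with probability $C(1+A)n^{-c}$.

**Lemma 10.** For every $r\in(0,1)$ there are $\sigma,c,C>0$ such that the following holds. If $1\le b\le\sqrt{\log n}$, the point $x$ is $(b,\sigma)$-balanced, and the set $E$ is invariant, then
$$\Pr[N_r(x)\in E]\le e^{Cb^2}\gamma(E)^c .$$

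Lemma 10 replaces the Krawtchouk bound. For vectors it again comes from AM–GM, now applied to a permanent. For matrices it comes from coupling two Dyson Brownian motions.

Section 2 deduces the theorem, and Sections 3–5 prove the lemmas. Two estimates on the matrix statistics $s_j$ are deferred to Section 6.

## 2 Small advantage plus noise fools invariant tests

The operator $T_r$ multiplies the degree-$j$ Hermite component by $r^j$, and this also defines $T_z$ for complex $|z|\le1$. The degree-$k$ likelihood ratio of $N_r(P)$ is $T_rL$. So if $Q$ is $P$ or any noisy copy of it, then
$$|\mathbb E[q(Q)]|\le(1+A)\|q\|_2\qquad\text{whenever }\deg q\le k. \tag{1}$$
We also use hypercontractivity: $\|T_rf\|_p\le\|f\|_2$ for $p\ge2$ and $r\le(p-1)^{-1/2}$.

In [DILV24] the smoothed test is approximated by its low-degree part. We need to apply (1) to the square of the approximation, so we approximate in $L_4$ instead. The next claim is the dual form of a heat-smoothing estimate of Mendel and Naor [MN14]. The use of a conformal map follows Eskenazis and Ivanisvili [EI20].

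**Claim 11.** For every $r\in(0,1)$ there is $\theta<1$ such that, for every $f\colon V\to[-1,1]$ and every $d$, some polynomial $q$ of degree at most $d$ has $\|T_rf-q\|_4\le\theta^d$. If $f$ is invariant, then $q$ can be chosen invariant.

*Proof.* Fix $a\in[0,1)$ and a complex $\zeta$ with $|\zeta|<1/\sqrt3$. Write $x=\sqrt a\,y+\sqrt{1-a}\,y'$ with $y,y'$ independent Gaussians. Apply $T_\zeta$ to $f(x)$ in the variable $y'$, and then take the conditional expectation given $x$. The result is $T_{a+(1-a)\zeta}f$, as one checks on the functions $e^{\langle v,x\rangle-|v|^2/2}$.

Since $T_{\zeta/|\zeta|}$ is unitary, hypercontractivity in $y'$ shows that this result has $L_4$ norm at most $1$. Thus $\|T_zf\|_4\le1$ on the open convex set
$$\Omega:=\bigcup_{0\le a<1}\{z:|z-a|<(1-a)/\sqrt3\}.$$
Let $\varphi$ map $\Omega$ conformally onto the unit disc with $\varphi(0)=0$, and put $\theta:=|\varphi(r)|$.

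Suppose $\|\psi\|_{4/3}\le1$ and $\psi$ annihilates the polynomials of degree at most $d$. The function $z\mapsto\mathbb E[\psi\,T_zf]$ is bounded by $1$ on $\Omega$. It is analytic there, as one sees by approximating $\psi$ with $L_2$ functions. It vanishes to order $d+1$ at $0$, so by the Schwarz lemma its value at $r$ is at most $\theta^{d+1}$ in absolute value. Duality gives $q$, and averaging over the group makes $q$ invariant. ∎

*Proof of Theorem 5.* Let $r:=\rho^{1/3}$, $Q:=N_{r^2}(P)$, and $g:=T_rf$. Then $\mathbb E[f(N_\rho(P))]=\mathbb E[g(Q)]$.

Let $p$ be the group average of the density of $Q$ with respect to $\gamma$. The set $E:=\{p>n\}$ is invariant and has $\gamma(E)\le1/n$. Take $\sigma$ from Lemma 10, decreasing it if necessary so that $\sigma<1$. Put $b^2=\varepsilon\log n$, with $\varepsilon$ so small that the bound in that lemma is $n^{-\Omega(1)}$. Lemmas 9 and 10 give
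$$Q(E)\le\eta:=C(1+A)n^{-c}.$$

By Claim 11 there is an invariant $q$ of degree at most $k/2$ with $\|g-q\|_4\le1/n$. Outside $E$, invariance gives
$$\mathbb E_Q\big[|g-q|1_{E^c}\big]=\mathbb E\big[p\,1_{p\le n}|g-q|\big]\le\sqrt n\,\|g-q\|_2\le n^{-1/2}.$$
By (1), $\mathbb E_Q[q^2]\le(1+A)\|q\|_4^2\le4(1+A)$. So inside $E$, Cauchy–Schwarz gives
$$\mathbb E_Q\big[|g-q|1_E\big]\le\eta+2\sqrt{(1+A)\eta}.$$
Finally, $\mathbb E_Q[q]=\mathbb E[L\cdot T_{r^2}q]$. This is within $(1+A)/n$ of $\mathbb E[L\cdot T_{r^2}g]=\mathbb E[L\cdot T_\rho f]$. ∎

## 3 Small advantage implies balance

We now prove Lemma 9. Throughout this section, $b=\sqrt{\varepsilon\log n}$.

### 3.1 Vectors

We will use Mehler's formula on the diagonal:
$$\sum_{j\ge0}\theta^jh_j(y)^2=(1-\theta^2)^{-1/2}\exp\Big(\frac{\theta y^2}{1+\theta}\Big),\qquad 0<\theta<1. \tag{2}$$

When $j$ is of order $\log n$, the fourth moment of $s_j$ is too large for a direct use of (1). We will truncate $h_j$ and use the next claim.

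**Claim 12.** Let $1/n\le v\le1$, and let $\psi\colon\mathbb R\to[-1,1]$ have $\|\psi\|_2\le v/\sqrt n$. If $k\ge C\log n$ and $y\sim N_r(P)$, then
$$\mathbb E\Big[\Big(\sum_i\psi(y_i)-n\,\mathbb E\psi\Big)^2\Big]\le C(1+A)\sqrt v.$$

*Proof.* We first sandwich $\phi:=T_r\psi$ between polynomials. The Gaussian integral defining $\phi$ extends to an entire function with $|\phi(z)|\le\exp(C(\operatorname{Im}z)^2)$.

Let $d$ be large and even, and put $R:=8\sqrt d$. On the Bernstein ellipse of $[-R,R]$ with parameter $e^\xi$, where $\xi\le1$, we have $|\phi|\le e^{Cd\xi^2}$. So the Chebyshev truncation $q$ of degree $d$ has error at most $2e^{Cd\xi^2-d\xi}/(e^\xi-1)$ on $[-R,R]$. For a small constant $\xi$ this is at most $Ce^{-cd}$.

Outside $[-R,R]$, Chebyshev's growth bound gives $|q(t)|\le2(2t/R)^d$. Hence for all real $t$,
$$|\phi(t)-q(t)|\le w(t):=Ce^{-cd}+3(2t/R)^d.$$
Since $\|(2t/R)^d\|_4\le2^{-d}$, some $d=O(\log n)$ gives $\|w\|_4\le n^{-2}$.

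Put
$$S(x):=\sum_i(\phi(x_i)-\mathbb E\psi),\qquad S_q:=\sum_i(q(x_i)-\mathbb E\psi),\qquad S_w:=\sum_iw(x_i).$$
By independence, $\|S\|_4^4\le3v^4+4v^2$. Also $|S-S_q|\le S_w$ and $\|S_w\|_4\le1/n$. So $S^2$ is bounded pointwise by the polynomial $2S_q^2+2S_w^2$, whose $L_2$ norm is at most $Cv$. By (1),
$$\mathbb E[S(P)^2]\le C(1+A)v. \tag{3}$$

Given $x\sim P$, the sum in the claim has mean $S(x)$ and variance at most $\sum_iT_r(\psi^2)(x_i)$. By (3) applied to $\psi^2$, this last sum has expectation at most $v^2+\sqrt{C(1+A)v}$. Adding the two contributions proves the claim. ∎

*Proof of Lemma 9 for vectors.* Let $y\sim N_r(P)$, and let $\kappa\le1/20$ be a small constant. We consider three ranges of $j$.

**Case 1: $j\le\kappa\log n$.** Choose an even $m$ with $\kappa\log n\le jm\le3\kappa\log n$. For independent copies $\xi_i$ of a centered variable $\xi$ and $p\ge2$, Rosenthal's inequality in the form of [Pin94] gives
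$$\Big\|\sum_{i\le n}\xi_i\Big\|_p\le C\big(\sqrt{pn}\,\|\xi\|_2+p\,n^{1/p}\|\xi\|_p\big).$$
By hypercontractivity, $\|h_j\|_{2m}\le(2m)^{j/2}\le e^{jm}\le n^{3\kappa}$. Therefore $\|s_j\|_{2m}\le C_0\sqrt m$ for an absolute constant $C_0$. This is at most $b$ if $3C_0^2\kappa\le\varepsilon$. Applying (1) to $s_j^m$ gives
$$\Pr\big[|s_j(y)|>be^{\sigma j}\big]\le(1+A)e^{-\sigma jm}\le(1+A)n^{-\sigma\kappa}.$$

**Case 2: $j\ge C_1\log n$.** Apply (1) to each $y_i^m$, where $m$ is the least even integer above $2\log n$. Except with probability $(1+A)/n$, we get $|y_i|\le e\sqrt{2m}$ for all $i$. On this event, (2) with $\theta=e^{-\sigma}$ gives $|s_j(y)|\le n^Ce^{\sigma j/2}$ for all $j$. For a suitable $C_1$, this is at most $e^{\sigma j}$ throughout the range.

**Case 3: $\kappa\log n<j<C_1\log n$.** Put $v:=n^{-\sigma\kappa}$ and $\Lambda:=\sqrt n/v$. Claim 12 applies to both
$$\psi_1:=1[|h_j|>\Lambda]\qquad\text{and}\qquad\psi_2:=\Lambda^{-1}h_j\,1[|h_j|\le\Lambda].$$
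Since $h_j$ has mean $0$ and variance $1$, both satisfy $n|\mathbb E\psi|\le v^2$. So except with probability $C(1+A)\sqrt v$, both sums $\sum_i\psi(y_i)$ are below $1$ in absolute value. The first bound says that no term was truncated. The second then says that $|s_j(y)|\le1/v\le e^{\sigma j}$.

A union bound over the $O(\log n)$ indices in Cases 1 and 3 finishes the proof. ∎

### 3.2 Matrices

We use the following moment bounds, proved in Section 6. Write $X_t:=N_{e^{-t}}(X)$.

**Lemma 13.** In the matrix setting:

1. Let $t\ge0$, $1\le b\le\log n$, and $jm\le n^{1/5}$. If $|s_i(X)|\le be^{ti/2}$ for all $i\le jm$, then $|\mathbb E[s_j(X_t)^m]|\le(24bjm)^m$.
2. If $jm\le n^{1/5}$, then $|\mathbb E[s_j(Z)^m]|\le(24jm)^m$.
3. If $m$ is even and $j,m\le\log^2n$, then $\|s_j\|_m\le28j\sqrt m$.

*Proof of Lemma 9 for matrices.* Let $Y\sim N_r(P)$ and $J:=\lceil(2/\sigma)\log n\rceil$. For $j\le2J$, let $m$ be the least even integer with $jm\ge\kappa\log n$.

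We have $j\le Ce^{\sigma j/8}$ and $m\le\kappa\log n+2$. So for a small constant $\kappa$, Lemma 13(3) gives $\|s_j\|_{2m}\le be^{\sigma j/8}$. By (1),
$$\Pr\big[|s_j(Y)|>be^{\sigma j/4}\big]\le(1+A)n^{-\sigma\kappa/8}.$$

Suppose none of these events occurs. Since $e^{\sigma J/2}\ge n$,
$$\operatorname{tr}C_J(Y)^2=2n+s_{2J}(Y)\le e^{\sigma J}.$$
Write any eigenvalue as $z+1/z$, where either $|z|=1$ or $z$ is real with $|z|>1$. The last display forces $|z|\le e^{\sigma/2}$. Hence $|s_j(Y)|\le2ne^{\sigma j/2}\le e^{\sigma j}$ for every $j>2J$. ∎

## 4 Balanced vectors plus noise avoid small symmetric sets

The Krawtchouk bound of [DILV24] controls elementary symmetric polynomials by the first two power sums. We need a version for elements of a Hilbert space. It must not lose a factor exponential in the degree, because the noise rate may be small.

The centered case of the next lemma is essentially a permanent bound of Han and Niles-Weed [HN24], whose Gaussian representation we also use.

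**Lemma 14.** Let $v_1,\dots,v_n$ lie in a real Hilbert space. Put $\bar v:=\frac1n\sum_iv_i$ and $\Sigma:=\frac1n\sum_iv_iv_i^\top$. If $\|\Sigma\|\le1-\delta$ with $\delta>0$, then
$$\frac1{n!}\operatorname{per}\big[1+\langle v_i,v_j\rangle\big]_{i,j}\le\exp\Big(\frac{n|\bar v|^2+\operatorname{tr}\Sigma}{\delta}\Big).$$

*Proof.* We may work in the span of the $v_i$. Let $(\zeta_0,\zeta)$ be a standard complex Gaussian vector. By Wick's formula and AM–GM, the permanent equals
$$\mathbb E\prod_i|\zeta_0+\langle\zeta,v_i\rangle|^2\le\mathbb E\Big[\Big(\frac1n\sum_i|\zeta_0+\langle\zeta,v_i\rangle|^2\Big)^n\Big].$$
The quadratic form on the right has matrix $\begin{pmatrix}1&\bar v^\top\\ \bar v&\Sigma\end{pmatrix}$. Let its eigenvalues be $\lambda_0\ge\lambda_1\ge\dots\ge0$, and note that $\lambda_0\ge1$. Since $\mathbb E|\zeta_0|^{2m}=m!$, the right side equals
$$n!\sum_{m_0+m_1+\dots=n}\ \prod_a\lambda_a^{m_a}\le n!\,\lambda_0^n\prod_{a\ge1}(1-\lambda_a)^{-1}.$$

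Interlacing gives $\lambda_1\le1-\delta$, and taking traces gives $\sum_{a\ge1}\lambda_a\le\operatorname{tr}\Sigma$. So the product is at most $e^{\operatorname{tr}\Sigma/\delta}$. Finally, the inequality $2\alpha\langle\bar v,w\rangle\le\alpha^2|\bar v|^2/\delta+\delta|w|^2$ shows that $\lambda_0\le1+|\bar v|^2/\delta$. ∎

*Proof of Lemma 10 for vectors.* The $i$-th coordinate of $N_r(x)$ has density $1+v_i$ with respect to the one-dimensional Gaussian, where
$$v_i:=\sum_{j\ge1}r^jh_j(x_i)\,h_j .$$
Since $E$ is invariant, we may replace the product density by its symmetrization. The squared $L_2$ norm of the latter is $\frac1{n!}\operatorname{per}[1+\langle v_i,v_j\rangle]$. By Cauchy–Schwarz and Lemma 14, it suffices to show
$$n|\bar v|^2\le Cb^2,\qquad\operatorname{tr}\Sigma\le Cb^2,\qquad\|\Sigma\|\le r. \tag{4}$$

Put $a:=r/(1+r)<1/2$. Choose $\tau\in(r,1)$ with $\tau^2>2a$, and then $\sigma$ with $\tau e^\sigma<1$. The first bound in (4) holds because $n|\bar v|^2=\sum_jr^{2j}s_j(x)^2$.

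**The trace.** Suppose exactly $m\ge1$ coordinates have $|x_i|\ge t$. Let $\psi(y):=1[|y|\ge\tau t]$ and $\beta:=\mathbb E\psi\le e^{-\tau^2t^2/2}$. Each of these $m$ coordinates has $T_\tau\psi(x_i)\ge1/2$. Expanding $\psi$ in Hermite polynomials and using Cauchy–Schwarz,
$$\frac m{2n}\le\beta+n^{-1/2}\sum_{j\ge1}\tau^j\hat\psi_js_j(x)\le\beta+Cb\sqrt{\beta/n}\le\frac1{4n}+Cb^2\beta.$$
So $m/n\le Cb^2e^{-\tau^2t^2/2}$. Integrating over $t$ gives $\frac1n\sum_ie^{ax_i^2}\le Cb^2$. By (2), for every $J\ge0$,
$$\frac1n\sum_i\sum_{j>J}r^{2j}h_j(x_i)^2\le Cb^2r^J. \tag{5}$$
The case $J=0$ is the bound on the trace.

**The norm.** Split $\Sigma$ into blocks at $J:=\lceil(\log\log n)^2\rceil$. By (5), the block with indices above $J$ has norm $o(1)$.

For $j,l\le J$, the polynomial $h_jh_l-1[j=l]$ has mean zero, degree at most $2J$, and $L_2$ norm at most $3^J$. Since $x$ is balanced, its average over the coordinates of $x$ is at most $C^Jb/\sqrt n=n^{-1/2+o(1)}$ in absolute value. So the block with indices up to $J$ has norm $r^2+o(1)$.

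The norm of a positive semidefinite operator is at most the sum of the norms of its two diagonal blocks. This proves (4). ∎

### 4.1 Finite alphabets

Let $\pi$ be a fixed distribution of full support on a finite set $\Gamma$. Replace $\gamma$ by $\pi^n$, and let $N_\rho$ resample each coordinate with probability $1-\rho$. A function has degree at most $k$ if it is a sum of functions of $k$ coordinates. Theorem 5 and Corollary 6 then hold with constants depending on $\pi$.

Indeed, take an orthonormal basis $1,h_1,\dots,h_{|\Gamma|-1}$ and define the finitely many $s_j$ as before. Section 2 uses three ingredients, and each carries over.

- Lemma 9 follows from Case 1 alone, since the $h_j$ are bounded.
- In Lemma 10 we have $v_i=r\sum_{j\ge1}h_j(x_i)h_j$. Balance gives $n|\bar v|^2\le Cb^2$ and $\Sigma=r^2I+o(1)$, and hence (4).
- In Claim 11, $T_{a+(1-a)\zeta}$ is the average of the operators that apply $T_\zeta$ to a random set of coordinates, chosen independently with probability $1-a$. Hypercontractivity holds with a constant $c_\pi>0$ in place of $1/\sqrt3$.

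### 4.2 Logarithmic degree is necessary

*Proof of Claim 7.* Let the coordinates of $P$ be independent samples from the Gauss–Hermite quadrature rule with $m$ nodes. The rule is exact below degree $2m$, so $\mathrm{Adv}_{2m-1}(P)=0$.

The rule is supported on the zeros of $h_m$. The polynomial $\sqrt{(2m)!}\,h_{2m}-m!\,h_m^2$ has degree below $2m$, so the rule gives $h_{2m}$ the mean $-m!/\sqrt{(2m)!}\le-2^{-m}$. After noise, this mean is at most $-(\rho^2/2)^m$.

The nodes lie in $[-2\sqrt m,2\sqrt m]$. So (2) with $\theta=1/8$ bounds the second moment of $h_{2m}$ after noise by $C^m$. For $m=\lfloor c\log n\rfloor$, Chebyshev's inequality shows that a threshold on $\frac1n\sum_ih_{2m}(y_i)$ has error $o(1)$ under both distributions. ∎

## 5 Balanced matrices plus noise avoid small spectral sets

We show that noise brings the spectrum of a balanced matrix within Euclidean distance $O(b/\sqrt n)$ of a Gaussian spectrum, in mean square under a suitable coupling. The coupling drives two Dyson Brownian motions with the same noise, as in [BEYY16]. Convergence of this process in total variation was studied in [BCL23] on the time scale $\log n$. Here balance lets us stop after constant time.

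Call a spectrum $\lambda_1<\dots<\lambda_n$ *tame* if $|s_j(\lambda)|\le\sqrt n$ for all $j\le n^{1/10}$. Let $\xi_i$ be the $i/n$ quantile of the semicircle law on $[-2,2]$, and let $I_n:=[-2-n^{-1/6},\,2+n^{-1/6}]$. The next claim is proved in Section 6.

**Claim 15.** A tame spectrum lies in $I_n$ and satisfies $|\lambda_i-\xi_i|\le Cn^{-1/60}$ for all $i$.

We will use three classical facts.

- By Jackson's theorem, a $K$-Lipschitz function on $[-2,2]$ is uniformly within $CK/d$ of a polynomial of degree below $d$.
- By Markov's inequality and Chebyshev's growth bound, a polynomial of degree $d\le n^{1/12}$ that is bounded by $1$ on $[-2,2]$ has derivative at most $Cd^2$ in absolute value on $I_n$.
- The polynomials $U_{j-1}:=C_j'/j$, for $j\ge1$, are orthonormal for the semicircle law.

The following inequality says that two spectra with similar statistics $s_j$ can differ only by an oscillating displacement.

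**Lemma 16.** There is a constant $M_0$ such that the following holds for integers $M_0\le M\le\log^{11}n$. Let $\lambda,\mu$ be tame, let $\delta:=\lambda-\mu$, and put
$$\mathcal D:=\sum_{i<j}\frac{(\delta_i-\delta_j)^2}{(\lambda_i-\lambda_j)(\mu_i-\mu_j)},\qquad S:=\sum_{j\le M^6}\big(s_j(\lambda)-s_j(\mu)\big)^2.$$
Then $n|\delta|^2\le CM^{-1/3}\mathcal D+CM^2S$.

*Proof.* Divide $[n]$ into $M$ consecutive blocks with sizes between $n/(2M)$ and $2n/M$. Let $\bar\delta$ be obtained by averaging $\delta$ within each block.

The semicircle quantile function is Hölder continuous with exponent $2/3$. So by Claim 15, both $\lambda$ and $\mu$ vary by at most $CM^{-2/3}$ within a block. Keeping only the pairs inside blocks gives
$$\mathcal D\ge cM^{4/3}\cdot\frac nM\,|\delta-\bar\delta|^2. \tag{6}$$

To bound $\bar\delta$, fix a block $B$ and let $I$ be the smallest interval containing its quantiles. Put $\chi(t):=\max\{0,\,1-M^4\operatorname{dist}(t,I)\}$. Then $\chi(\xi_i)=1_B(i)$ for all but $Cn/M^4$ indices.

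Choose a polynomial $p$ of degree below $M^6$ that is within $C/M^2$ of $\chi$ on $[-2,2]$. Let $p_i$ be the average of $p$ between $\mu_i$ and $\lambda_i$. By Claim 15, $|p_i-p(\xi_i)|\le CM^{12}n^{-1/60}\le M^{-2}$. Therefore
$$\sum_i(p_i-1_B(i))^2\le Cn/M^4.$$

Write $p=\sum_{j\le M^6}\alpha_jU_{j-1}$. Orthonormality gives $\sum_j\alpha_j^2\le C$. Integrating $p$ from $\mu_i$ to $\lambda_i$ and summing over $i$,
$$\sum_ip_i\delta_i=\sum_j\frac{\alpha_j}j\big(s_j(\lambda)-s_j(\mu)\big).$$
By Cauchy–Schwarz, $(\sum_{i\in B}\delta_i)^2\le CS+Cn|\delta|^2/M^4$. Summing over the blocks gives
$$n|\bar\delta|^2\le CM^2S+Cn|\delta|^2/M^2.$$
Combine this with (6) and $|\delta|^2=|\delta-\bar\delta|^2+|\bar\delta|^2$. For $M\ge M_0$, the last term can be absorbed into the left side. ∎

**Lemma 17.** Fix $\sigma>0$, and let $X$ be $(b,\sigma)$-balanced with $1\le b\le\sqrt{\log n}$. The ordered spectra $\lambda$ of $X_{3\sigma}$ and $\mu$ of $Z$ can be coupled so that $\mathbb E[n|\lambda-\mu|^2]\le Cb^2$.

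*Proof.* The ordered eigenvalues of the Ornstein–Uhlenbeck process $X_t$ solve Dyson's equation
$$d\lambda_i=\frac2{\sqrt n}\,dB_i+\Big(-\lambda_i+\frac2n\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}\Big)dt.$$
From distinct initial points, this equation has a unique strong solution, and the points never collide ([RS93]; see also [AGZ10, Section 4.3]).

At time $2\sigma$, start $\lambda$ from the spectrum of $X_{2\sigma}$ and $\mu$ from an independent Gaussian spectrum. Drive both with the same Brownian motions. Then $\mu$ is stationary. The noise cancels in $\lambda-\mu$, and $y:=n|\lambda-\mu|^2$ satisfies
$$y'=-2y-4\mathcal D. \tag{7}$$

For $t\ge2\sigma$, parts 1 and 2 of Lemma 13 apply to $\lambda(t)$ and $\mu(t)$. They give three bounds.

- Taking $m=40$, both spectra are tame except with probability $n^{-10}$.
- Since $\operatorname{tr}X^2=n+s_2(X)$, we have $\mathbb E[y^2]\le Cn^4$.
- Taking $m=2$, we have $\mathbb E[S]\le Cb^2M^{18}$.

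By the first two bounds, the event that a spectrum is not tame contributes at most $1$ to $F(t):=\mathbb E[y(t)]$. By (7) and Tonelli's theorem, $F$ is nonincreasing and absolutely continuous. Lemma 16 now gives constants $c_1>0$ and $C_1\ge1$ such that $F'\le-c_1M^{1/3}(F-C_1b^2M^{20})$ almost everywhere. Hence
$$F(t+M^{-1/6})\le e^{-c_1M^{1/6}}F(t)+C_1b^2M^{20}. \tag{8}$$

Choose a constant power of two $M_1\ge M_0$ with $e^{-c_1M_1^{1/6}}\le2^{-21}$ and $10M_1^{-1/6}\le\sigma$. Apply (8) successively to the powers of two from the largest one not exceeding $2\log^{10}n$ down to $M_1$.

After the step for $M$ we have $F\le2C_1b^2M^{20}$. For the first step, this follows from $F(2\sigma)\le Cn^2$ and $M\ge\log^{10}n$. For each later step it follows by induction from the choice of $M_1$. The steps take total time at most $10M_1^{-1/6}\le\sigma$. Therefore $F(3\sigma)\le2C_1M_1^{20}b^2$. ∎

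*Proof of Lemma 10 for matrices.* Define $\sigma$ by $r=e^{-4\sigma}$. We may assume $0<\gamma(E)<1$. Put $u:=T_{e^{-\sigma}}1_E$ and $g:=\sqrt{\log(1/u)}$.

We first recall the standard fact that $g$ is Lipschitz. The derivative of $\log u$ in a unit direction $v$ is $(e^{2\sigma}-1)^{-1/2}$ times the mean of $\langle v,Z\rangle$ conditioned on an event of probability $u$. Applying Jensen's inequality to $e^{s\langle v,Z\rangle}$ and optimizing $s$ bounds this mean by $\sqrt{2\log(1/u)}$. So $g$ is $K$-Lipschitz, with $K$ depending only on $\sigma$.

Let $m:=\mathbb E[g(X_{3\sigma})]$. Since $g$ is invariant, Lemma 17 gives $\mathbb E[g]\le m+Cb$. By Jensen's inequality and the Gaussian Poincaré inequality,
$$\log\frac1{\gamma(E)}=-\log\mathbb E[e^{-g^2}]\le\mathbb E[g^2]\le(\mathbb E g)^2+K^2\le2m^2+Cb^2.$$
Gaussian concentration gives $\Pr[g(X_{3\sigma})\le m/2]\le e^{-m^2/(8K^2)}$. Therefore
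$$\Pr[N_r(X)\in E]=\mathbb E\big[e^{-g(X_{3\sigma})^2}\big]\le e^{-m^2/4}+e^{-m^2/(8K^2)}\le e^{Cb^2}\gamma(E)^c.\qquad∎$$

## 6 Bounds on Chebyshev traces

It remains to prove Lemma 13 and Claim 15. It is classical that the $s_j$ asymptotically diagonalize the fluctuations of Gaussian matrices and their dynamics [Joh98, Cab01]. We need a quantitative form for a deterministic starting point.

With $U_{-1}=0$, we have $C_j=U_j-U_{j-2}$ and $xU_{j-1}=U_j+U_{j-2}$ for $j\ge1$. We also have
$$\frac{U_{j-1}(x)-U_{j-1}(y)}{x-y}=\sum_{a+a'=j-2}U_a(x)U_{a'}(y),\qquad U_aU_{a'}=\sum_{i=0}^{\min(a,a')}U_{|a-a'|+2i}.$$
Put $u_a:=\operatorname{tr}U_a(X)$ and $w_{a,a'}:=\frac1n\operatorname{tr}(U_aU_{a'})(X)$. Then $u_0=n$. For $a\ge1$ we have $u_a=s_a+s_{a-2}+\cdots$, where the sum runs over positive indices.

Let $\mathcal L$ be the generator of $T_{e^{-t}}$. For a polynomial $q$, Dyson's equation gives
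$$\mathcal L\operatorname{tr}q(X)=-\operatorname{tr}Xq'(X)+\frac1n\sum_{i,l}\frac{q'(\lambda_i)-q'(\lambda_l)}{\lambda_i-\lambda_l}+\frac1n\operatorname{tr}q''(X),$$
where the terms with $i=l$ are read as $q''(\lambda_i)$. Substituting $q=C_j$ and separating the terms that contain $u_0$ gives
$$\mathcal Ls_j=-js_j+\frac jn\sum_{\substack{a+a'=j-2\\a,a'\ge1}}u_au_{a'}+j\sum_{a+a'=j-2}w_{a,a'}. \tag{9}$$
Products are handled by
$$\mathcal L(FG)=F\mathcal LG+G\mathcal LF+2\langle\nabla F,\nabla G\rangle,\qquad\langle\nabla s_j,\nabla s_l\rangle=2jl\,w_{j-1,l-1}. \tag{10}$$

### 6.1 Proof of Lemma 13

**Part 1.** Treat $s_1,s_2,\dots$ as formal variables, giving $s_i$ weight $i$. Equations (9) and (10) define an operator on formal polynomials that agrees with $\mathcal L$ after evaluation. It preserves the finite-dimensional space of polynomials of weight at most $d:=jm$.

Put $B:=24bd$, so that $4d^3B\le n$. For $t\ge0$, let $\|Q\|_{(t)}$ be the result of replacing each coefficient of $Q$ by its absolute value and each $s_i$ by $Be^{ti/2}$. The identities above give
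$$\|u_a\|_{(t)}\le aBe^{ta/2}\quad(a\ge1),\qquad\|w_{a,a'}\|_{(t)}\le2e^{t(a+a')/2}\quad(a+a'\le d).$$
So every monomial $H$ of weight $\ell\le d$ satisfies
$$\|\mathcal LH+\ell H\|_{(t)}\le\ell\Big(\frac{d^3B}n+\frac{2d}B+\frac{4d}{B^2}\Big)\|H\|_{(t)}\le\frac\ell2\|H\|_{(t)}.$$
The three terms come from the two sums in (9) and from the cross terms in (10).

Now consider the right derivative of $\|e^{t\mathcal L}Q\|_{(t)}$. A monomial of weight $\ell$ contributes, relative to its current size:

- $-\ell$ from the main term of $\mathcal L$;
- at most $\ell/2$ from the remainder;
- $\ell/2$ from the growth of the norm with $t$.

So the derivative is nonpositive. The hypothesis says that $|s_i(X)|\le Be^{ti/2}$ for $i\le d$. With $Q=s_j^m$ we conclude that
$$|\mathbb E[s_j(X_t)^m]|\le\|e^{t\mathcal L}Q\|_{(t)}\le\|Q\|_{(0)}=B^m.$$

**Part 2.** Apply part 1 to any fixed $X$ with $b=1$, and let $t\to\infty$.

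**Part 3.** By (10),
$$|\nabla s_j|^2=2j^2\Big(1+\frac1n\sum_{i=1}^{j-1}u_{2i}\Big).$$
By part 2, this has $L_m$ norm at most $4j^2$. Pisier's Gaussian inequality [Pis86] states that $\|F-\mathbb EF\|_m\le2\sqrt m\,\|\nabla F\|_m$. Since $|\mathbb Es_j|\le24j$, we get $\|s_j\|_m\le24j+4j\sqrt m\le28j\sqrt m$. ∎

### 6.2 Proof of Claim 15

Let $J:=\lfloor n^{1/10}/2\rfloor$. Tameness gives $\sum_iC_J(\lambda_i)^2=2n+s_{2J}\le3n$. If $|\lambda_i|=2\cosh t$ with $t\ge0$, then $e^{2Jt}\le3n$. This places every $\lambda_i$ in $I_n$.

Let $\phi\colon\mathbb R\to[-1,1]$ be $1$-Lipschitz, and let $p$ be its Jackson approximation of degree below $d:=\lfloor n^{1/20}\rfloor$. On $I_n$,
$$|p-\phi|\le C/d+Cd^2n^{-1/6}\le Cn^{-1/20}.$$
The coefficients of $p$ in the basis $U_a$ are bounded by a constant, and $|u_a|\le a\sqrt n$ for $1\le a\le d$. So the average of $p$ over the $\lambda_i$ is within $Cd^2/\sqrt n$ of its semicircle average. The two averages of $\phi$ therefore differ by at most $Cn^{-1/20}$.

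Apply this to ramps of height and width $n^{-1/40}$. It follows that the empirical and semicircle distribution functions differ by at most $Cn^{-1/40}$. Since the quantile function is Hölder continuous with exponent $2/3$, and $\lambda_i\in I_n$, we obtain $|\lambda_i-\xi_i|\le Cn^{-1/60}$. ∎
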